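\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Jsp}{J_{\mathrm{sp}}}

\begin{document}

\title[Continuity of the surface phase transition]{On the continuity of the surface phase transition of the three-dimensional Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Ising model on the half-space $\Z^2\times\Z_{\ge0}$, with coupling $J$ in the boundary plane and $K$ on all other edges. We prove that the surface magnetization vanishes on the whole surface transition line, including the special point, where the bulk is itself critical. This answers a question of Ge, Li, Mei and Xia. We first show that, in any layered ferromagnet, finiteness of the susceptibility of a plane forces the correlations in that plane to decay like a negative power of the logarithm of the distance, with constants that do not depend on the other layers. We then deduce a bound on the magnetization of the plane. Applied to the half-space, these estimates give a modulus of continuity that is uniform along the transition line, and uniqueness of the Gibbs state on it.
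\end{abstract}

\maketitle

\section{\bf Introduction and Main results}

The surface of a magnet can order at a temperature at which its interior is still disordered. The standard model for this effect is the semi-infinite Ising model \cite{BH,D,FP}. Its spins $\sigma_v=\pm1$ sit on $\Z^2\times\Z_{\ge0}$, and its formal Hamiltonian is
\begin{equation}\label{eq.model}
-J\sum_{uv\subset\Sigma}\sigma_u\sigma_v-K\sum_{uv\not\subset\Sigma}\sigma_u\sigma_v ,\qquad \Sigma:=\Z^2\times\{0\},
\end{equation}
where the sums run over nearest-neighbour edges. Let $K_c$ be the critical coupling of the homogeneous model on $\Z^3$, and let $m^+(J,K):=\av{\sigma_0}^+_{J,K}$ be the magnetization of a surface spin in the plus state. For $0<K\le K_c$ set
\[
J_c(K):=\inf\{J\ge0\,|\,m^+(J,K)>0\},\qquad \Jsp:=\lim_{K\uparrow K_c}J_c(K).
\]
The function $J_c$ is non-increasing. Its graph over $(0,K_c)$ is the \emph{surface transition line}, the endpoint $(\Jsp,K_c)$ is the \emph{special point}, and the segment $\{0<J<\Jsp,\ K=K_c\}$ is the \emph{ordinary transition line}. All three transitions are predicted to be continuous \cite{D}.

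The rigorous study of \eqref{eq.model} goes back to Fr\"ohlich and Pfister \cite{FP}, who showed in particular that $K_c\le J_c(K)<\infty$. Recently Ge, Li, Mei and Xia \cite{GLMX} proved that the surface transition is sharp. To our knowledge, its continuity was understood in two situations only:
\begin{enumerate}
\item $K=0$. The surface is then a planar Ising model, whose magnetization is explicit \cite{Y}.
\item The analogue of \eqref{eq.model} in dimension $d\ge4$. As observed in \cite{GLMX}, the argument of Aizenman, Duminil-Copin and Sidoravicius \cite{ADS} can then be adapted, by applying the infrared bound \cite{FSS} in the directions parallel to the surface.
\end{enumerate}
In dimension three the surface has only two directions, and the infrared bound, of order $|k|^{-2}$, is not integrable. The first open problem of \cite[Section 1.4]{GLMX} asks for a proof that
\begin{equation}\label{eq.problem}
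m^+(J_c(K),K)=0\quad\text{for }0<K\le K_c,\qquad\text{and}\qquad J_c(K_c)=\Jsp .
\end{equation}
For Bernoulli percolation on slabs, continuity was proved in \cite{DST} by gluing paths whose planar projections cross. That method uses the bounded thickness of the slab. At the special point the bulk correlation length is infinite, and no such thickness is available.

In this paper we prove \eqref{eq.problem} by means of estimates in which the bulk plays no role. We therefore work with a general \emph{layered ferromagnet}. Let $\Gamma$ be a finite or countable set with a distinguished element $o$. We identify the plane $\Sigma:=\Z^2\times\{o\}$ with $\Z^2$, and we use the following assumptions on an Ising model on $\Z^2\times\Gamma$.
\begin{itemize}
\item[(H1)] The only interactions are a coupling $J_z\ge0$ between $(x,z)$ and $(x',z)$ when $|x-x'|_1=1$, and a coupling $K_{zz'}\ge0$ between $(x,z)$ and $(x,z')$.
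\item[(H2)] The coupling $s:=J_o$ of the plane $\Sigma$ satisfies $s\ge s_0>0$.
\item[(H3)] The couplings are the pointwise limit of a non-decreasing sequence of couplings of the form (H1), for each of which $\sum_{x\in\Sigma}\av{\sigma_0\sigma_x}<\infty$ in the free state at zero field.
\end{itemize}
Thus (H3) covers the models in which $\Sigma$ has finite susceptibility, and also the critical models that bound this regime. Our notation is as follows:
\begin{itemize}
\item $\av{\cdot}_{s,h}$ is the infinite-volume state with free boundary conditions and a field $h\ge0$ acting on $\Sigma$ only. The couplings other than $s$ are kept fixed.
\item $m(s,h):=\av{\sigma_0}_{s,h}$, and $g_{s,h}(x):=\av{\sigma_0\sigma_x}_{s,h}$ for $x\in\Sigma$.
\item $g=g_s:=g_{s,0}$, and $g(n):=g(n,0)$ for an integer $n\ge0$.
\item $\hat g(k):=\sum_xg(x)e^{ik\cdot x}$ for $k\in[-\pi,\pi]^2$, when $g$ is summable.
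\item $\sigma_A:=\prod_{v\in A}\sigma_v$, and $\av{f;f'}:=\av{ff'}-\av f\av{f'}$.
\end{itemize}
These objects have some classical properties, which we check in the appendix.

\begin{prop}\label{prop.basic}
Assume (H1).
\begin{itemize}
\item[(i)] The correlations $\av{\sigma_A}_{s,h}$ are invariant under the symmetries of $\Z^2$. They are non-decreasing in $h$ and in all the couplings, and continuous along non-decreasing sequences of couplings.
\item[(ii)] For $0\le t\le 1/4$ we have $\av{\sigma_A}_{s+t,h}\le\av{\sigma_A}_{s,h+8\sqrt t}$.
\item[(iii)] The function $g(x_1,x_2)$ is non-increasing in $|x_1|$ and in $|x_2|$, and $g(|x|_1)\le g(x)\le g(|x|_\infty)$.
\item[(iv)] If $g$ is summable, then $u\mapsto(1-\cos u)\,\hat g(u,0)$ is non-decreasing on $[0,\pi]$, and
\begin{align}
0\le\hat g(k)&\le\hat g(|k|_\infty,0),\label{eq.axis}\\
\hat g(k)+\hat g\big(k+(\pi,\pi)\big)&\ge\hat g(\kappa,0)\qquad\text{whenever }|k|_1\le\kappa\le\pi.\label{eq.diag}
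\end{align}
\end{itemize}
\end{prop}

Our first result says that finiteness of the susceptibility, however large its value, implies a fixed rate of decay.

\begin{theorem}[Uniform decay]\label{th.decay}
There are an absolute constant $\gamma>0$ and a constant $C=C(s_0)$ such that every model satisfying (H1--H3) obeys
\[
g(x)\le C\big(\log(2+|x|_1)\big)^{-\gamma}\qquad\text{for all }x\in\Sigma.
\]
\end{theorem}

The constants depend neither on $\Gamma$ nor on the couplings outside $\Sigma$. The same is true for the response to a field or to an increase of $s$.

\begin{theorem}\label{th.magn}
Assume (H1--H3). There is $C=C(s_0)$ such that for all $t,h\ge0$ with $0<t+h<1/2$,
\[
m(s+t,h)\le C\Big(\log\frac1{t+h}\Big)^{-\gamma/2}.
\]
\end{theorem}

As an application we obtain \eqref{eq.problem} in a quantitative form.

\begin{theorem}[Continuity of the surface transition]\label{th.surface}
For the model \eqref{eq.model} we have $J_c(K_c)=\Jsp$. Moreover, there is an absolute constant $C$ such that the following holds for every $0<K\le K_c$.
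\begin{enumerate}
\item $m^+(J_c(K),K)=0$, and
\[
m^+(J_c(K)+t,K)\le C\Big(\log\frac1t\Big)^{-\gamma/2}\qquad\text{for }0<t<\tfrac12 .
\]
\item For $0\le J\le J_c(K)$ there is exactly one Gibbs state. It satisfies
\[
\av{\sigma_0\sigma_x}_{J,K}\le C\big(\log(2+|x|_1)\big)^{-\gamma}\qquad\text{for all }x\in\Sigma .
\]
\end{enumerate}
\end{theorem}

Being an infimum of continuous functions, $m^+$ is upper semicontinuous. It is therefore jointly continuous in $(J,K)$ at every point of the surface line, of the ordinary line, and at the special point.

Let us describe the mechanism behind Theorem \ref{th.decay}. Suppose that $g\ge\eps$ up to distance $2n^2$, and lower $s$ by $n^{-100}$. We show that this hardly changes $g$ up to distance $2n^2$, but makes it negligible at distance $n^{102}$. The Fourier transform of the perturbed two-point function must then carry a mass of order $\eps$ on $O(\log n)$ dyadic shells, at frequencies below $n^{-1/2}$. In two dimensions, reflection positivity shows that no lower shell carries much more mass than the shell at frequency $n^{-1/2}$. That shell therefore has mass at least $c\eps/\log n$, and it is insensitive to the perturbation. Since $\sum_j1/j$ diverges and the total mass is one, this cannot happen for all $n=2^j$.

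Several ingredients are borrowed. Lemma \ref{lem.GL} is due to Ginibre and Lebowitz \cite{Gi,L}, and it was used to bound the derivative of the surface tension from below in \cite{LP}. The properties in Proposition \ref{prop.basic}(iv), including the use of diagonal reflections, follow \cite[Section 5]{ADC}. The two-arm estimate in Section \ref{ss.stab} is a variant of the argument of Aizenman, Kesten and Newman \cite{AKN,GGR} and of Hutchcroft's two-ghost inequality \cite{H1}. Hutchcroft \cite{H2} applied that inequality to random currents to prove H\"older continuity on nonamenable groups, and Raoufi \cite{R} proved continuity of the energy on amenable transitive graphs. A different inequality for moving sources along the surface appears in \cite{GLMX}.

We do not expect the logarithmic rates to be sharp. On the surface line the predicted decay is $|x|^{-1/4}$. This is the second open problem of \cite{GLMX}, and our method does not give a power law.

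Section \ref{s.prelim} recalls correlation inequalities and random currents. Theorem \ref{th.decay} is proved in Section \ref{s.decay}, Theorem \ref{th.magn} in Section \ref{s.magn}, and Theorem \ref{th.surface} in Section \ref{s.surface}. Unless stated otherwise, $C$ denotes a constant depending only on $s_0$, which may change from line to line.

\section{Preliminaries}\label{s.prelim}

Throughout this section we consider Ising models on a finite set $V$, with couplings $J_{uv}\ge0$ and fields $h_v\ge0$.

\subsection{Correlation inequalities}

We use Griffiths' inequalities $\av{\sigma_A}\ge0$ and $\av{\sigma_A;\sigma_B}\ge0$, and the FKG inequality, which holds for fields of any sign; see \cite[Chapter 3]{FV}. We also use the GHS inequality \cite{GHS}, which states that $\partial_{h_u}\partial_{h_v}\av{\sigma_y}\le0$. The next lemma passes to infinite volume by taking limits.

\begin{lemma}[Ginibre, Lebowitz]\label{lem.GL}
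For all vertices $x,y,u,v$,
\begin{equation}\label{eq.GL1}
\av{\sigma_x\sigma_y;\sigma_u\sigma_v}\ge\av{\sigma_x\sigma_u}\av{\sigma_v\sigma_y}-\av{\sigma_x\sigma_v}\av{\sigma_u\sigma_y}.
\end{equation}
If $\av\cdot'$ is a second model with $0\le J'\le J$ and $0\le h'\le h$, then
\begin{equation}\label{eq.GL2}
\av{\sigma_u\sigma_v}-\av{\sigma_u\sigma_v}'\ge\big|\av{\sigma_x\sigma_u}\av{\sigma_x\sigma_v}'-\av{\sigma_x\sigma_v}\av{\sigma_x\sigma_u}'\big| .
\end{equation}
\end{lemma}

\begin{proof}
Sample $\sigma$ and $\sigma'$ independently from the two models, and put $\tau=\sigma\sigma'$. Given $\tau$, the spins $\sigma$ form an Ising model with couplings $J_{ab}+J'_{ab}\tau_a\tau_b\ge0$ and fields $h_a+h'_a\tau_a\ge0$. Hence
\[
\E\big[\sigma_A(1-\tau_u\tau_v)(1\pm\tau_x\tau_u)\big]\ge0
\]
for every $A$. Expanding with $\sigma_A=\sigma_u\sigma_v$ gives \eqref{eq.GL2}. Expanding with $\sigma_A=\sigma_x\sigma_y\sigma_u\sigma_v$ and two identical models gives \eqref{eq.GL1}.
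\end{proof}

\subsection{Random currents}

Join each $v\in V$ to a ghost vertex by an edge with coupling $h_v$. A current $\nn$ assigns an integer $\nn_e\ge0$ to each edge, ghost edges included. Its weight is $w(\nn)=\prod_eJ_e^{\nn_e}/\nn_e!$. Its source set $\partial\nn$ consists of the vertices of $V$ at which the total current is odd. For $A\subset V$ and a set $\mathcal E$ of pairs of currents, let
\[
\W^A[\mathcal E]:=\frac1{Z^2}\sum_{\partial\nn_1=A,\ \partial\nn_2=\emptyset}w(\nn_1)w(\nn_2)\mathbf 1_{\mathcal E}(\nn_1,\nn_2),\qquad Z:=\sum_{\partial\nn=\emptyset}w(\nn).
\]
The measure $\W^A$ has total mass $\av{\sigma_A}$, so $\W^\emptyset$ is a probability measure.

An edge is \emph{open} if $\nn_1+\nn_2$ is positive on it. We write $\cC(x)\subset V$ for the cluster of $x$ formed by the open edges \emph{other than ghost edges}. A vertex is \emph{marked} if its ghost edge is open, and a cluster is marked if it contains a marked vertex. The switching lemma \cite{GHS,A} gives
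\begin{equation}\label{eq.switch}
\W^{A\triangle\{x\}}[\cC(x)\text{ is marked}]=\av{\sigma_A}\av{\sigma_x}.
\end{equation}
In particular $\W^\emptyset[\cC(x)\text{ is marked}]=\av{\sigma_x}^2$.

Let $U\subset V$ contain $u$ but not $v$. Denote by $m_U(v)$ the magnetization at $v$ of the model restricted to $V\setminus U$. On the event $\{\cC(u)=U\}$ both currents vanish on the edges between $U$ and $V\setminus U$, so the sums over the two parts factorize. Let $A\subset U$, and let $\mathcal E$ be either the event $\{\cC(u)=U\}$ or the event $\{\cC(u)=U\text{ and it is marked}\}$. Applying \eqref{eq.switch} in $V\setminus U$ for the second identity, we get
\begin{equation}\label{eq.markov}
\W^{A\cup\{v\}}[\mathcal E]=\W^A[\mathcal E]\,m_U(v),\qquad
\W^{A}[\mathcal E,\ \cC(v)\text{ is marked}]=\W^A[\mathcal E]\,m_U(v)^2 .
\end{equation}

\section{Decay of the two-point function}\label{s.decay}

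In this section we prove Theorem \ref{th.decay}. We first reduce it to an estimate at a single scale, and derive this estimate from two lemmas. The lemmas are proved in the last two subsections.

\subsection{An estimate at a single scale}

Let $\varphi(k):=\cos^2k_1\cos^2k_2$. Then $\varphi^n$ is the characteristic function of the law $p_n$ of a lazy random walk on $(2\Z)^2$ after $n$ steps. This law is supported in $\{|x|_1\le4n\}$ and satisfies $p_n\le C/n$. For summable $g$ define
\[
\Phi_n:=\sum_xp_n(x)g(x)=\int_{[-\pi,\pi]^2}\varphi(k)^n\,\hat g(k)\,\frac{dk}{4\pi^2}.
\]
The sequence $\Phi_n$ is non-increasing, with values in $[0,1]$.

\begin{theorem}\label{th.scale}
Assume (H1), (H2), and that $g$ is summable. There are an absolute constant $c\in(0,1)$ and $n_0=n_0(s_0)$ such that
\[
\Phi_n-\Phi_{2n}\ge c\,\frac{g(2n^2)}{\log n}-\frac1n\qquad\text{for all }n\ge n_0 .
\]
\end{theorem}

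We postpone the proof and show first that this estimate is enough.

\begin{proof}[Proof of Theorem \ref{th.decay}]
By (H3) and Proposition \ref{prop.basic}(i), after replacing $s_0$ by $s_0/2$, we may assume that $g$ is summable. Splitting the sum defining $\Phi_{n^5}$ at $|x|_\infty=2n^2$, and using Proposition \ref{prop.basic}(iii), we find $\Phi_{n^5}\le g(2n^2)+C/n$. Put $a_j:=\Phi_{2^j}$. Theorem \ref{th.scale} gives, for $j\ge j_0(s_0)$,
\[
a_j-a_{j+1}\ge\frac cj\,a_{5j}-C2^{-j}.
\]
We sum this over $l\le j<2l$, where $l\ge j_0$. As $(a_j)$ is non-increasing,
\[
a_l\ge a_{2l}+\frac c2\,a_{10l}-C2^{-l}\ge\Big(1+\frac c2\Big)a_{10l}-C2^{-l}.
\]
Define $\gamma$ by $10^\gamma=1+c/2$. The numbers $b_i:=10^{\gamma i}a_{10^ij_0}$ satisfy $b_{i+1}\le b_i+C\,10^{\gamma i}2^{-10^i}$, so they are bounded by a constant depending only on $s_0$. Hence $a_l\le Cl^{-\gamma}$ for all $l\ge1$. Finally $g(4n)\le\Phi_n$ and $g(x)\le g(|x|_\infty)$ by Proposition \ref{prop.basic}(iii), which proves the theorem.
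\end{proof}

The proof of Theorem \ref{th.scale} rests on two lemmas. The first shows that a small decrease of $s$ has a strong effect at large distances.

\begin{lemma}\label{lem.line}
Assume (H1) and $\sum_{n\ge0}g_s(n)<\infty$. Then for $0<t\le s$,
\[
\sum_{n\ge0}g_{s-t}(n)\le\frac2t .
\]
\end{lemma}

The second controls the effect of a perturbation at moderate distances. It does not assume any decay of correlations.

\begin{lemma}\label{lem.stab}
Assume (H1) and (H2). Let $h,\eps>0$ and $r\ge1$ be such that $g_{s,h}(y)\ge\eps$ for $|y|_1\le r$. Then
\[
0\le g_{s,h}(x)-g_s(x)\le C\,r\,\eps^{-2}h^{1/8}\qquad\text{for }|x|_1\le r .
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th.scale}]
Let $\eps:=g(2n^2)$, so that $g(x)\ge\eps$ for $|x|_1\le2n^2$. If $\eps\le1/n$ the assertion follows from $\Phi_n\ge\Phi_{2n}$. So we assume $\eps>1/n$, and we set
\[
t:=n^{-100},\qquad R:=n^{102},\qquad\kappa:=n^{-1/2},\qquad f:=g_{s-t}.
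\]
We take $n_0$ so large that $t\le\min\{1/4,s_0/2\}$. Proposition \ref{prop.basic}(i) and (ii) give $f\le g\le g_{s-t,8\sqrt t}$. We can thus apply Lemma \ref{lem.stab} at coupling $s-t$, with $h=8\sqrt t$ and $r=2n^2$. After increasing $n_0$ we obtain
\begin{equation}\label{eq.close}
0\le g(x)-f(x)\le Cn^4t^{1/16}=Cn^{-9/4}\le\frac1{2n}\qquad\text{for }|x|_1\le2n^2 .
\end{equation}
In particular $f\ge\eps/2$ on this set. Since $f$ is summable and $f(0)=1$, the measure $d\nu:=\hat f(k)\,dk/4\pi^2$ is a probability measure on $[-\pi,\pi]^2$.

\smallskip
\emph{Step 1: the mass at low frequencies.} Let $\psi(k):=\cos^2(k_1/2)\cos^2(k_2/2)$. Then $\psi^{n^2}$ is the characteristic function of a probability supported in $\{|x|_1\le2n^2\}$. Also $\psi^{n^2}\le e^{-n/4}$ when $|k|_\infty>\kappa$, because $\cos^2y\le e^{-y^2}$ for $|y|\le\pi/2$. Therefore
\[
\frac\eps2\le\int\psi^{n^2}d\nu\le\nu(|k|_\infty\le\kappa)+e^{-n/4}.
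\]
Next let $B:=\{0,\dots,R-1\}^2$. If $|k|_\infty\le1/R$, then $|R^{-2}\sum_{x\in B}e^{ik\cdot x}|^2\ge\cos^4(1/2)\ge1/2$. With Proposition \ref{prop.basic}(iii) and Lemma \ref{lem.line}, this yields
\[
\nu\big(|k|_\infty\le1/R\big)\le\frac2{R^4}\sum_{x,y\in B}f(x-y)\le\frac2{R^2}\sum_{|x|_\infty<R}f(x)\le\frac{8}{R}\sum_{j\ge0}f(j)\le\frac{16}{tR}=\frac{16}{n^2}.
\]
For $n_0$ large we have $e^{-n/4}+16/n^2\le1/(4n)\le\eps/4$, and so
\begin{equation}\label{eq.mass}
\nu\big(1/R<|k|_\infty\le\kappa\big)\ge\eps/4 .
\end{equation}

\emph{Step 2: a lower bound at frequency $\kappa$.} For $0<u\le\kappa\le1$ we have $1-\cos u\ge u^2/4$ and $1-\cos\kappa\le\kappa^2/2$. Hence Proposition \ref{prop.basic}(iv) gives $u^2\hat f(u,0)\le2\kappa^2\hat f(\kappa,0)$. By \eqref{eq.mass} and \eqref{eq.axis},
\begin{equation}\label{eq.shell}
\frac\eps4\le\frac1{4\pi^2}\int_{1/R}^\kappa8u\,\hat f(u,0)\,du\le\kappa^2\hat f(\kappa,0)\log R=102\,\kappa^2\hat f(\kappa,0)\log n .
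\end{equation}

\emph{Step 3: back to $g$.} Let $Q:=[\kappa/4,\kappa/2]\times[0,\kappa/2]$, a rectangle of area $\kappa^2/8$ on which $|k|_1\le\kappa$. On $Q$,
\[
\frac12\le\Big(1-\frac1{4n}\Big)^{2n}\le\varphi^n\le e^{-1/16},\qquad\text{so that}\qquad\varphi^n-\varphi^{2n}\ge\frac1{34}.
\]
The same holds on the translate $Q+(\pi,\pi)$ in the torus, since $\varphi$ is $\pi$-periodic in each variable. From \eqref{eq.diag} and \eqref{eq.shell} we get
\[
\sum_x\big(p_n(x)-p_{2n}(x)\big)f(x)=\int(\varphi^n-\varphi^{2n})\,d\nu\ge\frac{\kappa^2\hat f(\kappa,0)}{4\pi^2\cdot272}\ge\frac{c\,\eps}{\log n},
\]
with $c$ absolute. The laws $p_n$ and $p_{2n}$ are supported in $\{|x|_1\le8n\}\subset\{|x|_1\le2n^2\}$. By \eqref{eq.close}, replacing $f$ by $g$ lowers the left-hand side by at most $1/(2n)$.
\end{proof}

\subsection{The sum of the correlations along a line}

\begin{proof}[Proof of Lemma \ref{lem.line}]
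For $0\le b\le s$ let $\ell(b):=\sum_{n\ge0}g_b(n)$. This is a finite non-decreasing function. In finite volume, the derivative of $\av{\sigma_0\sigma_y}$ with respect to the coupling of $\Sigma$ is the sum of the nonnegative terms $\av{\sigma_0\sigma_y;\sigma_u\sigma_v}$ over the edges $uv$ of $\Sigma$. Take $y=(n,0)$ with $n\ge1$. Keep only the edges with $u=(j,l)$ and $v=(j+1,l)$, where $0\le j<n$ and $0\le l\le L$, and bound their contributions by \eqref{eq.GL1}. Integrating over $[b_1,b_2]\subset[0,s]$ and passing to infinite volume, we obtain
\[
g_{b_2}(n)-g_{b_1}(n)\ge\int_{b_1}^{b_2}\sum_{l=0}^L\ \sum_{\substack{i,j\ge0\\ i+j=n-1}}\big[g_b(j,l)g_b(i,l)-g_b(j+1,l)g_b(i+1,l)\big]\,db .
\]
Each bracket is nonnegative by Proposition \ref{prop.basic}(iii). We may therefore let $L\to\infty$ and sum over $n\ge1$. Write $\ell_l:=\sum_{j\ge0}g_b(j,l)$. By Proposition \ref{prop.basic}(iii) again,
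\[
\sum_{j\ge l}g_b(j)\le\ell_l\le\ell(b)<\infty ,
\]
and $g_b(0,l)=g_b(l)$ by symmetry. After summation the integrand is
\[
\sum_{l\ge0}\Big[\ell_l^2-\big(\ell_l-g_b(l)\big)^2\Big]\ge\sum_{l\ge0}g_b(l)\,\ell_l\ge\sum_{0\le l\le j}g_b(l)g_b(j)\ge\frac12\ell(b)^2 .
\]
Thus the function $H(b):=\ell(s-t)+\frac12\int_{s-t}^b\ell^2$ satisfies $1\le H\le\ell$ on $[s-t,s]$. It follows that $H'\ge H^2/2$ almost everywhere, and so
\[
\frac1{\ell(s-t)}\ge\frac1{H(s-t)}-\frac1{H(s)}\ge\frac t2 .\qedhere
\]
\end{proof}

\subsection{Stability under a small field}\label{ss.stab}

We deduce Lemma \ref{lem.stab} from a statement on finite graphs.

\begin{claim}\label{cl.energy}
Consider a ferromagnet on a finite set $V$, with a field $h>0$ on a subset $S$ and no field elsewhere. Let $F$ be a set of edges with both ends in $S$, all with the same coupling $s>0$, such that each vertex meets at most four edges of $F$. Then
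\[
\sum_{uv\in F}\big(\av{\sigma_u\sigma_v}_h-\av{\sigma_u\sigma_v}_0\big)\le\frac{60}{\sqrt{\tanh s}}\;h^{1/8}\,|S| .
\]
\end{claim}

\begin{proof}[Proof of Lemma \ref{lem.stab}]
Apply Claim \ref{cl.energy} to $V=\{-N,\dots,N\}^2\times\Gamma_N$, where the finite sets $\Gamma_N\ni o$ increase to $\Gamma$. Take $S=V\cap\Sigma$, and let $F$ be the set of all edges in $S$. By monotonicity in the volume, the average of $\av{\sigma_u\sigma_v}_h$ over $F$ converges to $g_{s,h}(1)$ as $N\to\infty$, and likewise at zero field. Hence
\[
\delta:=g_{s,h}(1)-g_s(1)\le Ch^{1/8}.
\]
Let $u,v$ be neighbours in $\Sigma$ with $|u|_1,|v|_1\le r$. Inequality \eqref{eq.GL2} with $x=0$, divided by $g_{s,h}(u)g_{s,h}(v)$, reads
\[
\Big|\frac{g_s(u)}{g_{s,h}(u)}-\frac{g_s(v)}{g_{s,h}(v)}\Big|\le\frac{\delta}{\eps^2}.
\]
The ratio $g_s/g_{s,h}$ equals $1$ at the origin. Summing along a shortest path from $0$ to $x$ gives $1-g_s(x)/g_{s,h}(x)\le r\delta/\eps^2$. Since $g_{s,h}\le1$, the lemma follows.
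\end{proof}

\begin{proof}[Proof of Claim \ref{cl.energy}]
For $e=uv\in F$ define, at field $h$,
\[
D(e):=\W^{\{u,v\}}[\cC(u)\ne\cC(v)],\qquad T(e):=\W^\emptyset[\cC(u)\ne\cC(v),\text{ both are marked}].
\]
We shall prove that
\begin{equation}\label{eq.three}
h\,\frac{d}{dh}\av{\sigma_u\sigma_v}_h\le2D(e),\qquad D(e)^4\le T(e),\qquad\sum_{e\in F}T(e)\le\frac{22\sqrt h\,|S|}{\tanh^2s}.
\end{equation}
Since $|F|\le2|S|$, these bounds and H\"older's inequality give
\[
\frac d{dh}\sum_{uv\in F}\av{\sigma_u\sigma_v}_h\le\frac2h\,|F|^{3/4}\Big(\sum_{e\in F}T(e)\Big)^{1/4}\le\frac{2\cdot176^{1/4}}{\sqrt{\tanh s}}\,h^{-7/8}|S| ,
\]
and the claim follows by integration from $0$ to $h$.

\smallskip
\emph{Step 1: the first inequality in \eqref{eq.three}.} By \eqref{eq.switch},
\[
\frac d{dh}\av{\sigma_u\sigma_v}_h=\sum_{x\in S}\av{\sigma_u\sigma_v;\sigma_x}_h=\sum_{x\in S}\W^{\{u,v\}\triangle\{x\}}[\cC(x)\text{ is not marked}].
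\]
An unmarked cluster contains an even number of sources of $\nn_1$. So, on the last event, $\cC(x)$ contains exactly one of $u$ and $v$, and in particular $\cC(u)\neq\cC(v)$. Raise $\nn_1$ from $0$ to $1$ on the ghost edge of $x$. This multiplies the weight by $h$, changes the source set to $\{u,v\}$, and leaves all the clusters unchanged. In the new configuration $x$ is the only marked vertex of $\cC(u)$ or the only marked vertex of $\cC(v)$. Each configuration counted by $D(e)$ is therefore produced at most twice.

\smallskip
\emph{Step 2: the second inequality.} Introduce the intermediate quantity
\[
T_1:=\W^{\{u\}}[\cC(u)\ne\cC(v),\ \cC(v)\text{ is marked}].
\]
For $U$ containing $u$ but not $v$, let $\alpha(U):=\W^{\{u\}}[\cC(u)=U]$. By \eqref{eq.markov},
\[
D(e)=\sum_U\alpha(U)\,m_U(v),\qquad T_1=\sum_U\alpha(U)\,m_U(v)^2 .
\]
As $\sum_U\alpha(U)\le\av{\sigma_u}_h\le1$, the Cauchy--Schwarz inequality gives $D(e)^2\le T_1$. Now we condition on the other cluster. For $U$ containing $v$ but not $u$, let $\beta(U):=\W^\emptyset[\cC(v)=U\text{ and it is marked}]$. By \eqref{eq.markov}, with $u$ and $v$ exchanged,
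\[
T_1=\sum_U\beta(U)\,m_U(u),\qquad T(e)=\sum_U\beta(U)\,m_U(u)^2 .
\]
As $\sum_U\beta(U)\le1$, we get $T_1^2\le T(e)$.

\smallskip
\emph{Step 3: the third inequality.} We work under $\W^\emptyset$. Condition on the values of both currents outside $F$, and on their parities on $F$. This determines the set $\cM\subset S$ of marked vertices, and the set $F_0\subset F$ of edges on which both currents are even. The edges of $F\setminus F_0$ are open. The source constraints involve parities only, so the edges of $F_0$ are open independently with probability
\[
p:=1-\cosh^{-2}s=\tanh^2s .
\]
Let $\E$ denote the conditional expectation. For $e\in F_0$ put $\xi_e:=p-\mathbf 1\{e\text{ is open}\}$. For $U\subset V$, let $X(U)$ be the sum of $\xi_e$ over the edges of $F_0$ that meet $U$, and let $\tau(U)$ be the number of these edges.

Let $Y$ be the number of edges of $F$ joining two distinct marked clusters, and let $U_*$ be the union of the marked clusters. The edges counted by $Y$ are closed, hence lie in $F_0$ and have $\xi_e=p$. They are the only edges counted more than once in $\sum_{\cC\text{ marked}}X(\cC)$. Therefore
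\begin{equation}\label{eq.akn}
pY=\sum_{\cC\text{ marked}}X(\cC)-X(U_*).
\end{equation}

Given a fixed set of vertices, explore the union of their clusters by revealing, one at a time, the edges of $F_0$ that meet the part already discovered. The partial sums of the revealed $\xi_e$ form a martingale, kept constant once the exploration has ended. Its increments have variance at most $1/4$. Starting from $\cM$, this shows that $\E X(U_*)=0$. Starting from a vertex $x$, we get a martingale $(M^x_j)_{j\ge0}$ which equals $X(\cC(x))$ at time $\tau(\cC(x))$. Doob's inequality gives $\E\max_{j\le y}|M_j^x|\le\sqrt y$ for every real $y>0$. Decomposing dyadically, we deduce that
\[
\E\sup_{j>1/h}\frac{|M^x_j|}j\le\sum_{i\ge0}\frac{\sqrt{2^{i+1}/h}}{2^i/h}\le5\sqrt h .
\]
We charge each marked cluster with $\tau(\cC)\le1/h$ to one of its marked vertices. For the other clusters we use $\tau(\cC)\le4|\cC\cap S|$ and spread $|X(\cC)|$ evenly over $\cC\cap S$. This gives
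\[
\sum_{\cC\text{ marked}}|X(\cC)|\le\sum_{x\in\cM}\max_{j\le1/h}|M_j^x|+4\sum_{x\in S}\sup_{j>1/h}\frac{|M_j^x|}j .
\]
Together with \eqref{eq.akn}, we find $p\,\E Y\le|\cM|/\sqrt h+20\sqrt h\,|S|$.

It remains to remove the conditioning. Under $\W^\emptyset$, each of the two currents has mean $h\av{\sigma_x}_h\le h$ on the ghost edge of $x\in S$. So the mean of $|\cM|$ is at most $2h|S|$. The mean of $Y$ is $\sum_{e\in F}T(e)$, and the third inequality follows.
\end{proof}

\section{Vanishing of the magnetization}\label{s.magn}

\begin{proof}[Proof of Theorem \ref{th.magn}]
We first treat the case $t=0$. Let $0<h<1/2$ and $\eps:=m(s,h)^2$. By Griffiths' inequality and translation invariance, $g_{s,h}\ge\eps$ on all of $\Sigma$. Suppose that $\eps>h^{1/32}$, and take $r:=\lceil h^{-1/32}\rceil$. Lemma \ref{lem.stab} and Theorem \ref{th.decay} give
\[
\eps\le g_{s,h}(r)\le g(r)+Cr\eps^{-2}h^{1/8}\le C\big(\log(2+r)\big)^{-\gamma}+Ch^{1/32}\le C\Big(\log\frac1h\Big)^{-\gamma}.
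\]
The final bound also holds when $\eps\le h^{1/32}$. This is the assertion for $t=0$.

In general we may assume $t+h<10^{-4}$, since $m\le1$. Proposition \ref{prop.basic}(ii) then gives
\[
m(s+t,h)\le m(s,h+8\sqrt t)\le m\big(s,9\sqrt{t+h}\big),
\]
and we conclude by the first case.
\end{proof}

\section{Continuity of the surface transition}\label{s.surface}

We now return to the half-space. The model \eqref{eq.model} satisfies (H1) with $\Gamma=\Z_{\ge0}$, $o=0$ and $s=J$. Besides the bound $J_c(K)\ge K_c$ from \cite[Section 2.4]{FP}, we need two known results.

\begin{theorem}[{Ge, Li, Mei, Xia \cite[Theorem 1.1]{GLMX}}]\label{th.sharp}
If $0<K<K_c$ and $0<J<J_c(K)$, then $\av{\sigma_x\sigma_y}^+_{J,K}\le c^{-1}e^{-c|x-y|_1}$ for some $c=c(J,K)>0$ and all $x,y$.
\end{theorem}

\begin{theorem}[Aizenman, Duminil-Copin, Sidoravicius \cite{ADS}]\label{th.ads}
Let $\mu(r)$ be the magnetization at the centre of $\{-r,\dots,r\}^3$, for the homogeneous model with coupling $K_c$ and plus boundary conditions. Then $\mu(r)\to0$ as $r\to\infty$.
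\end{theorem}

Theorem \ref{th.magn} concerns a field acting on $\Sigma$ only, while the plus state also feels a boundary condition deep in the bulk. The next lemma shows that this makes no difference up to and including $K=K_c$.

\begin{lemma}\label{lem.plus}
For $J\ge0$, $0<K\le K_c$ and $h>0$ we have $m^+(J,K)\le m(J,h)$.
\end{lemma}

Granting the lemma, we can finish.

\begin{proof}[Proof of Theorem \ref{th.surface}]
Put $J_*:=J_c(K)$ if $K<K_c$, and $J_*:=\Jsp$ if $K=K_c$. The model with couplings $(J_*,K)$ satisfies (H2) with $s_0=K_c$. To check (H3), choose strictly increasing positive sequences $J^{(n)}\uparrow J_*$ and $K^{(n)}\uparrow K$. Then $K^{(n)}<K_c$ and $J^{(n)}<J_*\le J_c(K^{(n)})$. By Theorem \ref{th.sharp} the correlations at $(J^{(n)},K^{(n)})$ are summable in the plus state, and hence in the free state.

We apply Theorem \ref{th.magn} and Lemma \ref{lem.plus}, and let $h\downarrow0$. This gives
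\[
m^+(J_*+t,K)\le C\Big(\log\frac1t\Big)^{-\gamma/2}\qquad\text{for }0<t<\tfrac12,
\]
with $C$ absolute. By monotonicity in $J$, it follows that $m^+(J_*,K)=0$. For $K=K_c$ this implies $J_c(K_c)\ge\Jsp$. The reverse inequality holds because $J_c$ is non-increasing. So $J_*=J_c(K)$ in all cases, and (1) is proved.

For any vertex $v$ of the half-space, Griffiths' inequality at $(J_*,K)$ gives
\[
0=\av{\sigma_0}^+\ge\av{\sigma_0\sigma_v}^+\av{\sigma_v}^+ .
\]
All the couplings are positive, so $\av{\sigma_0\sigma_v}^+>0$ and $\av{\sigma_v}^+=0$. By monotonicity, $\av{\sigma_v}^+=0$ for all $J\le J_*$ as well. The plus and minus states are stochastically ordered and have the same one-site marginals, so they coincide and the Gibbs state is unique; see \cite[Chapter 3]{FV}. It is then the free state, and the bound in (2) follows from Theorem \ref{th.decay} at $(J_*,K)$ and monotonicity in $J$.
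\end{proof}

\begin{proof}[Proof of Lemma \ref{lem.plus}]
Let $L\ge2$ and $\Lambda:=\{-N,\dots,N\}^2\times\{0,\dots,L\}$. Each horizontal layer of $\Lambda$ has $n:=(2N+1)^2$ vertices. Let $\Xi^+(h)$ be the partition function in $\Lambda$ with plus boundary conditions and field $h$ on $\Sigma$. Let $\Xi(h,b)$ and $\av\cdot^\Lambda_{h,b}$ be the partition function and the state with free boundary conditions, field $h$ on $\Sigma$, and field $b$ on the top layer $\Lambda_{\rm top}$.

In $\Lambda$ with plus boundary conditions and any nonnegative field, each spin of $\Sigma\cap\Lambda$ has mean at least $m^+(J,K)$. Moreover, the Hamiltonians defining $\Xi^+(h)$ and $\Xi(h,K)$ differ only by the $O(NL)$ terms on the lateral boundary. Hence
\[
nh\,m^+(J,K)\le\log\frac{\Xi^+(h)}{\Xi^+(0)}\le\log\frac{\Xi(h,K)}{\Xi(0,K)}+O(NL).
\]
We write
\[
\log\frac{\Xi(h,K)}{\Xi(0,K)}=\log\frac{\Xi(h,0)}{\Xi(0,0)}+\int_0^K\sum_{y\in\Lambda_{\rm top}}\Big(\av{\sigma_y}^\Lambda_{h,b}-\av{\sigma_y}^\Lambda_{0,b}\Big)\,db .
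\]
By Griffiths' inequality the first term is at most $nh\,m(J,h)$. By the GHS inequality each difference in the sum is non-increasing in $b$, so it is at most its value at $b=0$, which is $\av{\sigma_y}^\Lambda_{h,0}$. The cube $y+\{-L+1,\dots,L-1\}^3$ does not meet $\Sigma$. Add its missing vertices and edges, fix all spins outside it to $+1$, and raise $K$ to $K_c$. Each operation increases the magnetization at $y$, so $\av{\sigma_y}^\Lambda_{h,0}\le\mu(L-1)$. Dividing by $nh$ and letting $N\to\infty$, we obtain
\[
m^+(J,K)\le m(J,h)+\frac Kh\,\mu(L-1).
\]
The last term tends to $0$ as $L\to\infty$, by Theorem \ref{th.ads}.
\end{proof}

\appendix
\section{}

This appendix contains the proof of Proposition \ref{prop.basic}.

\begin{proof}[Proof of Proposition \ref{prop.basic}]
(i) By Griffiths' inequalities, a finite-volume correlation with free boundary conditions is non-decreasing in the volume, the couplings and the field. The infinite-volume correlation is its supremum over all finite volumes. This gives monotonicity and invariance. Continuity along non-decreasing sequences follows by exchanging two suprema.

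\smallskip
(ii) An edge $uv$ with coupling $t$ can be replaced by a path $u,w,v$ through a new spin, with both couplings equal to $t'$, where $\tanh^2t'=\tanh t$. Indeed, summing over $\sigma_w$ restores the original weight up to a constant factor. For $t\le1/4$ we have $t'\le2\sqrt t$. In finite volume, regard each edge of $\Sigma$ with coupling $s+t$ as two parallel edges, and make this replacement for the one with coupling $t$. Fixing all new spins to $+1$ increases $\av{\sigma_A}$. It leaves the coupling $s$ on $\Sigma$, and an additional field of at most $4t'\le8\sqrt t$ at each of its vertices.

\smallskip
(iii) Let $\theta$ be the reflection of $\Z^2$ in a line $\{x_i=a\}$ with $a\in\frac12\Z$, or in a line $\{x_1\pm x_2=a\}$ with $a\in\Z$. We let $\theta$ act trivially on $\Gamma$, and we work at zero field in a $\theta$-invariant finite volume. If the mirror bisects edges, we insert a spin in the middle of each of them, as in (ii). By (H1), the spins on the mirror then separate the two sides. Conditionally on these spins, the two sides are independent and their laws are mirror images of each other.

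Let $x,y$ lie on the same closed side of the mirror, and let $f$ be a complex linear combination of spins on that side. Then
\begin{align}
\av{\sigma_x\sigma_y}-\av{\sigma_x\sigma_{\theta y}}&=\big\langle\mathrm{Cov}(\sigma_x,\sigma_y\,|\,\text{mirror})\big\rangle\ge0,\label{eq.mms}\\
\av{\bar f\cdot\theta f}&=\big\langle\,|\av{f\,|\,\text{mirror}}|^2\big\rangle\ge0,\label{eq.rp}
\end{align}
where \eqref{eq.mms} uses FKG. Both inequalities pass to infinite volume. They are the inequality of Messager and Miracle-Sol\'e \cite{MMS} and reflection positivity, respectively.

For $x_1\ge0$, reflecting in the vertical line of abscissa $x_1+\frac12$ gives $g(x_1+1,x_2)\le g(x_1,x_2)$. For $x_1\ge x_2\ge1$, reflecting in the line $\{y_1-y_2=x_1-x_2+1\}$ gives $g(x_1+1,x_2-1)\le g(x_1,x_2)$. Iterating these inequalities and using symmetry proves (iii).

\smallskip
(iv) Fix $k_2$, and set $q(n):=\sum_{l\in\Z}g(n,l)e^{ik_2l}$, which is real. Apply \eqref{eq.rp}, with the mirrors $\{x_1=0\}$ and $\{x_1=\frac12\}$, to
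\[
f=\frac1{\sqrt{2N+1}}\sum_{j\ge0}a_j\sum_{|l|\le N}e^{ik_2l}\sigma_{(-j,l)},
\]
where $(a_j)$ is real and finitely supported. Letting $N\to\infty$, we see that the matrices $(q(j+j'))_{j,j'\ge0}$ and $(q(j+j'+1))_{j,j'\ge0}$ are positive semidefinite. By Stieltjes' moment theorem, $q(n)=\int\lambda^nd\rho(\lambda)$ for $n\ge0$, with $\rho$ a positive measure on $[0,\infty)$. Since $q$ is summable, $\rho$ is carried by $[0,1)$. Therefore
\[
\hat g(k_1,k_2)=\int\frac{1-\lambda^2}{(1-\lambda)^2+2\lambda(1-\cos k_1)}\,d\rho(\lambda).
\]
As a function of $k_1\in[0,\pi]$, the integrand is nonnegative and non-increasing, and its product with $1-\cos k_1$ is non-decreasing. Together with the symmetry in $k_1$ and $k_2$, this gives the first assertion and \eqref{eq.axis}.

For \eqref{eq.diag}, consider the spins $\sigma_{(j+l,\,j-l)}$ of the even sublattice, indexed by $(j,l)\in\Z^2$. Their two-point function is $G(j,l):=g(j+l,j-l)$, which is even in each variable and symmetric. The reflections in $\{x_1+x_2=0\}$ and $\{x_1+x_2=1\}$ act on the indices by $(j,l)\mapsto(-j,l)$ and $(j,l)\mapsto(1-j,l)$. So the preceding argument applies to $G$, and $\hat G$ is non-increasing in the absolute value of each of its variables on $[-\pi,\pi]^2$. Moreover,
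\[
2\hat G(k_1+k_2,k_1-k_2)=\hat g(k)+\hat g\big(k+(\pi,\pi)\big).
\]
If $|k|_1\le\kappa\le\pi$, then $|k_1\pm k_2|\le\kappa$. The left-hand side is then at least $2\hat G(\kappa,\kappa)$, which equals $\hat g(\kappa,0)+\hat g(\kappa+\pi,\pi)\ge\hat g(\kappa,0)$.
\end{proof}

\end{document}
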